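# Minimum Fill-In: Approximation Within Any Fixed Power of the Optimum

Claude

*Autonomous unpublished manuscript*

**Abstract.** The order in which the rows of a sparse symmetric matrix are eliminated decides how many zeroes become nonzero. The minimum fill-in problem asks for an order that minimizes this number or, equivalently, for the fewest edges that make a graph chordal.

Agrawal, Klein, and Ravi [FOCS 1990] approximated the total number of nonzeros after elimination, which gives no guarantee on the number of new ones. For the latter, Natanzon, Shamir, and Sharan [STOC 1998] obtained the ratio $8\,\mathrm{opt}$. Cao and Sandeep [SODA 2017] ruled out approximation schemes unless P = NP.

We show that for every $\varepsilon>0$ there is a randomized polynomial-time algorithm with ratio $O(\mathrm{opt}^{\varepsilon})$ on all graphs. It rounds a linear program that records which pairs of vertices are separated by the neighborhood of a third.

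## 1 Introduction

A graph is *chordal* if it has no hole, that is, no induced cycle of length at least four. A *fill-in* of a graph $G$ is a set of non-edges whose addition makes it chordal, and $\mathrm{opt}=\mathrm{opt}(G)$ is the least size of one. Rose [17] showed that this is the least number of nonzeros created by symmetric Gaussian elimination on a matrix with pattern $G$. Yannakakis [20] proved that computing it is NP-hard.

Let $G$ have $n$ vertices and $m$ edges. Building on nested dissection [10], Agrawal, Klein, and Ravi [1] approximated $m+\mathrm{opt}$ within $O(\sqrt n\log^{3.5}n)$. A guarantee of this kind says little about a dense graph that is almost chordal. For opt itself, Natanzon, Shamir, and Sharan [16] refined the method of Kaplan, Shamir, and Tarjan [12] to find a fill-in of size at most $8\,\mathrm{opt}^2$ in polynomial time. To our knowledge no better ratio has been published for general graphs.

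On the other side, Cao and Sandeep [6] excluded approximation schemes unless P = NP. Bonnet [5] recently excluded constant ratios for treewidth and interval completion. These results leave open whether minimum fill-in is hard to approximate within some fixed power of $n$. We show that it is not.

**Theorem 1.1.** *For every $\varepsilon>0$ there is a randomized polynomial-time algorithm that returns a fill-in which, with high probability, has size $O(n^{\varepsilon})\cdot\mathrm{opt}$.*

**Theorem 1.2.** *The same holds with size $O(\mathrm{opt}^{1+\varepsilon})$.*

Like nested dissection, our algorithm builds the elimination order from its end. The difficulty is that a badly chosen separator can be expensive even when it is small. A long chain of large cliques needs no fill, but if a separator has a vertex at each end, every vertex of the chain may have to pay.

We therefore give each remaining vertex $u$ a preferred side, and call a pair $(z,u)$ bad if an already chosen vertex $z$ lies on another side. The algorithm has about $h$ levels. Each divides by $\rho=n^{1/h}$ the number of bad pairs that a newly chosen vertex can cause. A level may lose a fixed power of $\rho$ against the linear program, because these losses add up. It multiplies the number of inherited bad pairs by only about $\rho^{1/h}$.

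Several ingredients are borrowed. Our two splitting operations are approximate forms of the triangulation step of Berry et al. [4], which rests on the characterization of Lekkerkerker and Boland [14]. We use region growing [9, 13], local distributions [19], and cutting planes generated during rounding [7]. Recursion around clique separators with multicuts appears in work on chordal vertex deletion [2, 11]. Working with few, widely spaced scales follows Alon et al. [3].

Section 2 gives the relaxation, and Section 3 the subproblems and operations. Sections 4 and 5 describe the two halves of a level. Section 6 proves the theorems.

## 2 The relaxation

Adjacency and neighborhoods refer to $G$ unless another graph is named. We use two properties of a chordal graph $H$. It is the intersection graph of subtrees $T_v$ of a tree [15]. For every $v$, each component of $H-N_H[v]$ has a clique as its neighborhood [14].

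Say that $u$ *separates* $a$ from $b$ in $H$ if no $a$–$b$ path has all its inner vertices outside $N_H[u]$. Say that $v$ *links* $y$ to $a$ if $y\notin N_H[v]$, $a\in N_H(v)$, and $v$ does not separate $y$ from $a$.

**Lemma 2.1.** *The following hold in a chordal graph $H$.*

- *(a) Equal or adjacent vertices are never separated. If $u$ separates $a$ from $b$ and $w\notin N_H[u]$, then $u$ separates $w$ from $a$ or from $b$.*
- *(b) A vertex separates any two of its neighbors that are nonadjacent.*
- *(c) Let $uw$ be an edge, and let $c\notin N_H[u]$ and $c'\notin N_H[w]$ be equal or adjacent. Then $u$ separates $c$ from $w$, or $w$ separates $c'$ from $u$.*
- *(d) Let $a\in N_H(v)$. If $u$ separates $w$ from $a$, then $u$ separates $w$ from $v$, or $v$ separates $w$ from $a$.*
- *(e) If $v$ links $y$ to $a$, $v'$ links $a$ to $a'$, and $vv'$ is an edge, then $v'$ links $y$ to $a'$.*

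*Proof.* Part (a) follows by joining paths, and (b) is the clique property.

If (c) fails, the two paths give a connected set that contains a neighbor of $u$ and a neighbor of $w$, but no common neighbor. This yields a hole.

For (d), suppose neither conclusion holds. If $w\in N_H[v]$, then $w$ and $a$ are equal or adjacent. Otherwise, take a $w$–$v$ path whose inner vertices avoid $N_H[u]$. Its first neighbor of $v$ lies, as $a$ does, in the neighborhood of the component of $w$ in $H-N_H[v]$. So the path can be redirected to $a$.

In (e), let $C$ be the component of $y$ in $H-N_H[v]$. The clique $N_H(C)$ contains $a$, and hence not $v'$. Thus $C\cup\{a\}$ is connected and avoids $N_H[v']$. ∎

Fix an integer $k\ge\mathrm{opt}\ge1$; the algorithm tries all values. For every set of at most six vertices, the linear program has a distribution over the truth assignments to adjacency and separation among them that respect $E(G)$ and Lemma 2.1. These distributions agree on common subsets.

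Write $x_{ab}$ for the probability that $ab$ is an edge, with $x_{aa}=1$. Write $\sigma_u(a,b)$ for the probability that $u$ separates $a$ from $b$. We require $\sum_{ab\notin E(G)}x_{ab}\le k$. Every fill-in of size at most $k$ gives an *integral point*. Union bounds give

$$\sigma_u(a,b)\le1-x_{ab},\qquad \sigma_u(a,b)\le\sigma_u(a,w)+x_{uw}+\sigma_u(w,b),\tag{1}$$

$$1-x_{ab}\le\sigma_u(a,b)+(1-x_{ua})+(1-x_{ub})\quad(a,b\ne u),\tag{2}$$

$$\sigma_u(c,w)+\sigma_w(c',u)+x_{uc}+x_{wc'}\ge x_{uw}+x_{cc'}-1\quad(u\ne w),\tag{3}$$

$$\sigma_u(w,a)\le\sigma_u(w,v)+\sigma_v(w,a)\quad(a\in N(v)).\tag{4}$$

During rounding we *test* further linear inequalities. They hold at all integral points and have polynomially bounded coefficients. If one is violated by at least $1/8$, we stop, project the current point onto the part of the polytope satisfying it, and start again. Each projection, computed to inverse polynomial accuracy, reduces the squared distance to an integral point by $1/\mathrm{poly}(n)$. So there are polynomially many restarts, and it suffices to bound the expected cost of one run up to the moment it stops.

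**Parameters.** Fix $h\ge5$ and assume that $n$ is large in terms of $h$. Put

$$\rho=n^{1/h},\qquad\kappa=\rho^{1/h},\qquad\eta=\rho^{-5},\qquad s_i=\rho^i .$$

Let $\Gamma$ be a fixed power of $\rho$, chosen in Section 6. The notations $O$ and $\tilde O$ hide constants and powers of $\log n$, respectively, that may depend on $h$. The notation $O^*$ hides a power of $\rho$ whose exponent depends on neither $h$ nor $\Gamma$.

Let $d(u)=\sum_{w\notin N[u]}x_{uw}$. A non-edge $ab$ is *fat* if $x_{ab}>\eta$, and then $a,b$ are *fat partners*. There are at most $k/\eta$ fat pairs. A *$\tau$-clique* is a set in which all pairs have $x_{ab}\ge1-\tau$.

## 3 Jobs and cuts

We *place* the vertices one by one and eliminate them in the reverse order. The *cost* of placing $y$ is the number of placed non-neighbors of $y$ adjacent to its component in the unplaced graph. By the path characterization of fill edges [18], the size of the fill-in is the total cost.

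### Jobs

A *job* has a *territory* of unplaced vertices, a subset $A$ of *active* vertices that it must place, and a *boundary* $X$, the neighborhood of the territory. A job may be split into a first job and some later jobs. These run in turn, each to completion, so the boundary of a running job is already placed. A job may also be split into the components of its territory. A *branch* is a path in the resulting recursion tree.

The first job keeps the whole territory. It sees the parts that wait for later jobs in one of two forms.

A *sealed set* has a *representative* $q$ among its vertices. The unplaced neighbors of the set form its *gate*. Its placed neighbors are either *clean* or *passengers* of $q$; gate vertices become clean when placed. The gate and the clean vertices form a $\frac12$-clique inside $N(q)$. The *skeleton* of a job is the subgraph induced by its territory after each maximal sealed set is reduced to its representative.

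The vertices of the skeleton are *upper* or *lower*. The upper ones are the active vertices and some representatives whose gates lie in $A$. A component of the lower vertices is a *pocket*. Its neighborhood in the skeleton, also called its *gate*, lies in $A$. Every lower vertex has a length, and the length of a path is the sum over its vertices.

The *sources* of $z\in X$ are $z$ itself and the representatives in the skeleton of which $z$ is a passenger. Each source has *contacts*:

- For a representative $q$, the contact is $q$ if it is upper. Otherwise the contacts are the gate of its pocket.
- For the source $z$, they are its upper neighbors and the gates of the pockets containing a neighbor. Here we disregard representatives of which $z$ is a passenger.

A *call* of level $i$ starts with a job that has the following properties, where $s=s_i$ and $\theta$ is a *tolerance*.

**(J1)** There is a $\theta$-clique $K\subseteq X$, the *core*, containing no passengers. Some of its vertices are *anchors*; these are adjacent to all upper vertices.

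**(J2)** The gate of a pocket is an $\eta$-clique. For gate vertices $a,b$, the inner vertices of any $a$–$b$ path through the pocket have total length at least $1-x_{ab}$. For every $y$ in the pocket and $a$ in the gate, some anchor links $y$ to $a$ with probability at least $1-\theta$.

**(J3)** Every active $u$ has a function $\phi_u$ on $V(G)$. Either $\phi_u=\sigma_u(c_u,\cdot)$ for a *center* $c_u$ with $x_{uc_u}\le\eta$, or $\phi_u$ is $0$ on a $\theta$-clique of placed neighbors of $u$ and $1$ elsewhere. The centers are covered by $O(1)$ $\theta$-cliques. Say that $u$ is *above* $y$ if $\phi_u(y)>\theta$. Every upper vertex has $\tilde O(s)$ vertices above it, and anchors have none.

By (3), if two adjacent active vertices have centers in the same clique, one is above the other. A vertex without a center is above every upper vertex. Consequently:

$(\ast)$ If every vertex of a set of active vertices has at most $D$ vertices above it and at most $D$ fat partners in the set, and all pairs in the set are edges or fat, then the set has size $O(D)$.

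Give active vertices weight $\omega=1$. Give upper representatives a common weight $\omega=\tilde O(s)$ that is at least $s$ and bounds the size of their gates. This is possible by $(\ast)$ and the next property. Put $\hat d(w)=\sum x_{wy}\,\omega(y)$, summed over upper $y\notin N[w]$.

**(J4)** Active vertices have $d(u)\le\eta s$ and $\hat d(u)=\tilde O(s)$. The *volume* $\sum_{y\text{ upper}}\omega(y)(d(y)+\hat d(y))$ is at most $s^2$.

By (1), $\sigma_u(a,b)\le\phi_u(a)+\phi_u(b)+\theta$. By (2), (J1) and (J2), every contact $y$ of a core vertex $z$ has $x_{zy}\ge1-2\theta$.

A pair $(z,u)\in X\times A$ is *good* if every source $w$ of $z$ has $\phi_u(w)\le\theta$ and either $x_{uw}\le\eta$ or $w=z\in N(u)$. Otherwise it is *bad*. To *recenter* $u$, choose a center in the core if possible. Otherwise, let $\phi_u$ vanish exactly on $K\cap N(u)$. After this, a core vertex is bad at $u$ only if the pair is fat.

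The first call has level $h+5$, all vertices active, no centers, and $\theta=\log^{-a}n$. A call of level $i$ produces calls of level $i-1$, and a call of level $1$ places all its active vertices. Along a branch the tolerance is raised $O(1)$ times, each time to at most $\sqrt\theta$ times a power of $\log n$ independent of $a$. We take $a$ so large that all tolerances and accumulated errors are $o(1)$. Note that $\eta\ll\theta$.

The next lemma says that few vertices lie above any part of a near-clique.

**Lemma 3.1.** *Let $U$ be a set of active vertices and $Q$ a $\tau$-clique. Let $t=o(1)$ and $t'=t+\tau+2\lambda+3\eta$. Suppose each $u\in U$ has a vertex $v_u\in Q$ and a vertex $y_u$ with $x_{v_uy_u}\ge1-\lambda$ such that either*

- *$y_u\in\{v_u,u\}$ and $\phi_u(v_u)>t'$, or*
- *$x_{uv_u}\le\eta$ and $\phi_u(y_u)>t'$.*

*Suppose $u,v_u,y_u$ each have at most $D$ fat partners in $U$. Suppose also that, for $y\in\{u,y_u\}$, at most $D$ vertices $u'\in U$ have $\phi_{u'}(y)>t$. Then $|U|=O(D)$.*

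*Proof.* At most $D$ vertices lack a center, so we may assume all centers lie in one clique. By (3), $U$ spans at most $D|U|$ edges. Discard the $O(D|U|)$ ordered pairs $(u,u')$ in which $u'$ is adjacent to $u$, or is equal to or a fat partner of one of $u,v_u,y_u$.

Consider another pair. If $u'$ is adjacent to $v_u$ or $y_u$, then (1) gives $\phi_u(u')>t$. Otherwise, apply (1) to $\phi_{u'}$ along $y_u,v_u,v_{u'}$, continuing to $y_{u'}$ if $u'$ is of the second kind. This gives $\phi_{u'}(y_u)>t$. There are at most $2D|U|$ pairs of these two sorts, so $|U|^2=O(D|U|)$. ∎

### Cuts

To *cut* a vertex of the skeleton is to place it or, if it is a representative, to place its gate. The algorithm is organized in *phases*, with $\tilde O(1)$ on each branch. A phase assigns lengths to upper vertices, and a vertex that becomes lower keeps its length and weight. The phase *owns* these lengths and the vertices placed on account of them, even when this happens in a nested phase. It also owns the active vertices it cuts directly.

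A cutting operation acts on some upper vertices and pockets, which are said to *take part*. Vertices of length more than $\eta/10$ are cut first. The operation then either *separates* two sets at distance at least $\eta$, or *decomposes* the graph so that any two vertices in a remaining component were at distance at most $\eta$.

**Lemma 3.2.** *Suppose every lower vertex takes part in $O^*(1)$ operations on each branch. The operations can be performed so that a phase assigning total weighted length $L$ owns $O^*(L)$ vertices placed by them.*

*Proof.* Work in each component of the territory. Take the balls of radius $\eta/3$ around the two sets or, when decomposing, around two connected vertices at distance more than $\eta$. One ball accounts for at most half of the component, counting a representative together with its sealed set.

For each owner $c$, let $V_c(r)$ be a negligible inverse polynomial plus its weighted length within radius $r$ in this ball. The weight cut at radius $r$ is $V_c'(r)$, and $\int_0^{\eta/3}\sum_cV_c'/V_c\,dr=\tilde O(1)$. So some radius has $V_c'\le\tilde O(1/\eta)V_c$ for all $c$. Cut there, charge the vertices of the ball, and set it aside. When decomposing, repeat on the rest.

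Each operation charges a vertex at most once. Suppose it charges a lower vertex $y$ that survives. Once the job performing the operation is complete, the component of $y$ lies within the ball and its sealed sets, so its size has halved.

The jobs that charge $y$ form a forest of depth $O^*(1)$ under nesting. Those of equal depth run one after another, so there are $O(\log n)$ of them. Hence $y$ is charged $O^*(1)$ times. ∎

### Two ways to split a job

**Framing by a core vertex $v$.** Give each upper non-neighbor $y$ of $v$ the length $x_{vy}$. After cutting the long ones, decompose the graph formed by these vertices and the pockets adjacent to them. Each component containing an upper vertex becomes a pocket of the first, *inner*, job, in which $v$ is an anchor. Together with its sealed sets, the component is also the territory of a later, *outer*, job, in which its vertices keep their former roles.

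The first two assertions of (J2) for a new pocket follow from (1), (2), and (J2) for the old pockets. Also, $v$ links each formerly upper vertex of the pocket to each gate vertex with probability at least $1-\eta$. An absorbed old pocket has a gate vertex inside the new one. By Lemma 2.1(e), the linking error of its vertices grows by at most $\eta+1-x_{vv'}$, where $v'$ is an old anchor.

All fat partners of $v$ among the upper vertices are cut. Hence a representative adjacent to $v$ has its remaining gate in $N(v)$, and $v$ is not in the boundary of any outer job.

Let $\lambda(z)$ be the maximum of $1-x_{zy}$ over the contacts $y$ of $z$. If a core vertex $z$ is in the boundary of an outer job, it has a contact there. So for every upper vertex $y$ of that job, and every $y$ in its gate,

$$\sigma_v(z,y)\le\lambda(z)+\eta.\tag{5}$$

**Sealing by an active vertex $q$.** Give each upper $y\notin N[q]$ the length $x_{qy}$, and cut the long ones. We are given sets $S_0,S_1$ of upper vertices whose parts outside $N[q]$ are at distance at least $\eta$ in the skeleton minus $N[q]$. Separate these parts. Only pockets with a gate vertex outside $S_0\cup N[q]$ take part.

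Call the components meeting $S_0$ *near*. The new gate consists of the active neighbors of $q$ that lie in $S_0$ or are adjacent to a near component. All other upper vertices outside the near components, together with their adjacent pockets and sealed sets, form a sealed set with representative $q$. This set is the territory of a later job, the *block*. The block starts by placing $q$. Its core consists of $q$, the gate, and the clean vertices, which we specify in each use.

### Bookkeeping

Every source of a non-core vertex belongs to a *group*. Section 4 creates some groups that are $o(1)$-cliques. Every other such source joins the *cohort* of a call. For a cut vertex this is the call of its owner. For a new passenger source, or a vertex leaving the core, it is the current call. Representatives are counted once for each passenger.

A vertex owned by a phase of level $i$ was active when that phase began. It then had $\tilde O(s_i)$ vertices above it and at most $s_i$ fat partners. Afterwards only $O^*(s_i)$ functions $\phi_u$ are changed on any branch. So it enters the boundary with $O^*(s_i)$ bad pairs in total. This excludes the waiting jobs whose gates contain it, which we treat separately.

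In a call of level $i$, each active vertex will become a representative with total conditional probability $\tilde O(1/s_{i-1})$. Let $\omega^*(y)$ be the largest weight of $y$ in a call and its nested calls, counting a new representative with its weight at the next level. By (J3), (J4) and Chernoff bounds for adaptive sums, with high probability:

**(R)** The vertices above any active vertex have $\omega^*$-weight $\tilde O(s)$. Every active $u$ has $\sum_{y\notin N[u]}x_{uy}\,\omega^*(y)=\tilde O(s)$. The sum of $x_{yy'}\,\omega^*(y)\omega^*(y')$ over the non-edges is $\tilde O(s^2)$.

For the last bound, apply the Chernoff bound first to $\sum_y\omega^*(y)d(y)$, and then to the row sums as their vertices become representatives. Likewise, the calls of one level have expected total volume $\tilde O(k)$. We abandon a run in which any of the polynomially many high-probability events fails.

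Let $P_i$ be the total number of bad pairs at the starts of the level-$i$ calls. Let $N_i$ be the number of vertices owned by their phases, and $C_i$ the total size of their cohorts. Put

$$B=\sum_is_iN_i,\qquad W=k+\sum_i(P_i+s_iC_i).$$

Bounds involving these totals are meant in expectation.

## 4 Reducing the boundary

The first half of a call limits how many boundary vertices an active vertex can miss.

The *load* of $z\in X$ is its number of bad pairs plus the sum of $\hat d(w)$ over its sources $w$. The total load of a level is $O^*(W)$: the terms with $w=z$ are covered by the volume, and the others by (R). Call $z$ *spare* if its load at the start is at least $s$, or if it is cut after the start. Spare vertices leave the core.

**Lemma 4.1.** *A call can be split into jobs satisfying (J1)–(J4) with tolerance $\tilde O(\theta)$, in which every active vertex misses $\tilde O(\Gamma s+e)$ boundary vertices. Here $e$ is the number of spare vertices in the boundary. New bad pairs are fat or involve cut vertices.*

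*Each phase has a parameter $f>\Gamma s$ and owns $O^*(s)$ vertices. At its start, every active vertex misses $\tilde O(f)$ boundary vertices. The sum over all these phases of $f$ times the number of owned vertices is $O^*(W)$.*

We first describe a tool that is also used in Section 5.

### Spreading

Suppose we have a distribution on sets of upper vertices, and *base lengths* on the skeleton that extend those of the lower vertices. Let $b$ be the least value of $\sum\omega(p)\ell(p)$ over extra lengths $\ell\ge0$ on upper vertices with the following property: from every active vertex, the distance to a random set, capped at $1$, has expectation at least $\frac12$. This linear program can be solved using shortest paths.

To *spread* is to decompose with these lengths and split into components. Afterwards, each component with an active vertex meets a random set with probability at most $\frac23$.

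A *fan* consists of an active vertex and, for each set, either a path to it or no path. If $b>0$, duality gives a random fan such that, for a random set,

$$\Pr[\text{no path}]+\mathbb E[\text{base length}]\le\tfrac12,\qquad\Pr[p\text{ is on the path}]\le\frac{\omega(p)}{2b}\quad(p\text{ upper}).$$

In each use we define when a path *fails* in a chordal supergraph $H$. It always fails if it crosses a pocket between two vertices that are nonadjacent in $H$. Let $F$ be the linear function given by the union bound for a missing or failed path. We will have $F\le\frac58$ at the current point.

Suppose $H$ has $O(1)$ cliques such that, in every fan, sets of total probability at most $\frac14$ have a path that neither fails nor has an upper vertex in these cliques. Then

$$b\left(\tfrac34-F(H)\right)\le\tfrac12\,\omega(\text{upper vertices in these cliques}).\tag{6}$$

The right side has a linear bound. Suppose every upper vertex weighs at most $\Lambda$, and so do the vertices above any active vertex taken together. Divide a clique of $H$ into the representatives, the vertices without centers, and one part for each clique of centers. Each edge of $G$ within a part joins a vertex to one above it. So a part of weight $\Omega$ has $\Omega^2\le2\Lambda\Omega+2\Phi$, where $\Phi$ is the sum of $\omega(y)\omega(y')$ over the fill edges between upper vertices. Hence

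$$\text{every clique of }H\text{ has weight }O(\Lambda+\Phi/\Lambda).\tag{7}$$

We always test the inequality obtained from (6) and (7), with $\Lambda=\tilde O(s)$. It gives $b=\tilde O(s)$ whenever the volume is $\tilde O(s^2)$.

### Proof of Lemma 4.1

Keep $\theta$ fixed in the definition of bad pairs. Let $\tau$, initially $\theta$, be such that the core is a $\tau$-clique.

A core vertex $v$ is *astray* at $u$ if $\phi_u(v)>\theta+\tau+3\eta$. Core vertices have load less than $s$. By Lemma 3.1, only $\tilde O(s)$ active vertices have any core vertex astray. Anchors are never astray.

The gate of each outer job made in this proof becomes a group in that job. These gates will total $\tilde O(s)$ vertices on a branch. The other vertices that are neither spare nor in the core are *light*.

We proceed in *epochs* with $f=n,n/\rho,n/\rho^2,\dots$. At the start of an epoch there are at most $f$ light vertices, and every active vertex misses at most $f$ core vertices. Before each phase, stop if $f\le\Gamma s$ or $f\le e$.

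An epoch has at most $R=\tilde O(1)$ rounds, where $R$ depends only on $\log n$ and the number of groups at its start. Put $M=f/(4\rho R)$. Each round has two phases.

**First phase: every active vertex comes to miss at most $M$ core vertices.** We repeatedly halve the current bound $M'\le2f$. In one such stage, each core vertex that is not an anchor has an exponential clock of rate $1$, running for time $\Theta(\log n/M')$. When $v$ rings, cut the active vertices at which it is astray, and frame by $v$. An outer job resumes the phase from the time of its creation.

Fix an active $y$ and a core vertex $v'$ that it misses. Consider the core vertices $v$ with $x_{vy}\le\eta$ and $\sigma_v(y,v')\ge\frac13$. If one of them rings, then by (5), $y$ is cut or goes to a job whose boundary lacks $v'$. So at the end of the stage, every remaining $v'$ has fewer than $M'/10$ remaining vertices $v$ of this kind.

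By (3), for any two missed core vertices that are not fat partners of $y$, one is of this kind for the other. Since $y$ has at most $s\ll M'$ fat partners, it now misses at most $M'/2$ core vertices.

On a branch, a vertex active at the start of the stage misses $O(\log n)$ of the vertices that ring in it. This has three consequences.

1. The branch enters $O(\log n)$ outer jobs.
2. A pocket is absorbed $O(\log n)$ times. Indeed, by Lemma 2.1(e), the gate vertex through which it is first absorbed is linked with positive probability by each vertex that absorbs it later. It therefore misses them all.
3. Between absorptions, a pocket takes part in $O(\log n)$ operations. Suppose its gate has vertices $a,a'$ with $x_{va},x_{v'a'}\le\eta$. By (1) and (2), $va'$ and $v'a$ cannot both be edges. So one such gate vertex misses at least half of the ringing vertices concerned.

Thus Lemma 3.2 applies, and linking errors grow by $\tilde O(\tau)$. For a gate vertex $a$ and an active vertex $u$ of an outer job, $\phi_u(a)\le\phi_u(v)+\eta$. So $(a,u)$ is good or fat once the tolerance is raised.

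The phase lasts for time $O^*(1/f)$. It therefore owns $O^*(\text{load}/f)$ vertices in expectation, where the load is that of its job. It also owns only $O^*(s)$ vertices with high probability, since $\hat d(v)<s$ for core vertices and the volume is at most $s^2$.

**Second phase: the light vertices become fewer.** Count only vertices that have been light since the start of the epoch. If at most $f/(2\rho)$ remain, the epoch ends.

Otherwise, choose a multiset $\mathcal S$ of $N$ sources from one group, belonging to a $1/\tilde O(1)$ fraction of these vertices:

- If at least half of the vertices are passengers, choose representatives, so that the numbers contributed by the chosen vertices agree within a factor of two.
- Otherwise, choose vertices that are not passengers, each as its own source.

Let $\delta$ be a small constant. Cut each active $p$ at which more than $M$ core vertices are astray. Also cut $p$ if

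$$\#\{w\in\mathcal S:\text{the vertex with source }w\text{ is bad at }p\}+\sum_{w\in\mathcal S\setminus N[p]}x_{pw}\ \ge\ \delta N/2.$$

The number of these cuts is both $\tilde O(s)$ and $O^*(\text{load}/f)$.

Suppose a remaining active $p$ is adjacent to $\delta N/2$ members of $\mathcal S$ whose vertices are good at $p$. These members are not representatives. Form a new core from them and from the old core vertices that are adjacent to $p$ and not astray at it. By (2), this raises $\tau$ by $O(\theta)$. At most $2M$ vertices leave the core, and they form a new group.

If there is no such $p$, then every active $p$ has $\sum_{w\in\mathcal S}x_{pw}\le\delta N$. Spread the contact sets of $\mathcal S$, giving each upper $p$ the base length $\sum_{w\in\mathcal S\setminus N[p]}x_{pw}/(\delta N)$. The weighted sum of these lengths is both $O(s)$ and $O^*(\text{load}/f)$.

In either case, a constant fraction of $\mathcal S$ disappears from the light vertices of each resulting job. Let $n_{z,g}$ be the number of sources of $z$ in group $g$. The sum of $1+\sum_g\log(1+n_{z,g})$ over the counted vertices $z$ falls by a $1/\tilde O(1)$ fraction. This determines $R$. The epoch ends with at most $f/(2\rho)+2MR=f/\rho$ light vertices. There are $O(1)$ epochs on a branch, so there are $\tilde O(1)$ groups.

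It remains to bound $\sum fb$ over the spreading steps.

**Failure of a path.** A path to a contact $a$ of $w$ also fails in $H$ in these cases:

1. An upper vertex on it is equal or adjacent in $H$ to at least $3\delta N$ members of $\mathcal S$.
2. The contact arises from a pocket, and the link to $a$ by the anchor $v$ given by (J2) is absent.
3. The contact arises in this way, and $a$ separates at least $\sqrt\delta N$ members of $\mathcal S$ from $v$.

In $G$, an upper vertex on a path is equal or adjacent to at most $2\delta N$ members. For a representative, this follows by considering a gate vertex next to it, which has $x$-value at least $\frac12$ with each such member. So the base lengths cover case 1, as well as the crossings of pockets. Case 2 contributes $o(1)$ to $F$ at the current point. Case 3 contributes at most $\sqrt\delta+o(1)$ by Markov's inequality, since $\sigma_a(w',v)=o(1)$ for the sources $w'$ of good pairs. Thus $F\le\frac58$.

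Represent $H$ by subtrees, and choose a *point* in $T_w$ for each source $w$.

*Claim.* Let $r=O(1)$ nodes divide the tree into regions with at most $N/16$ points of $\mathcal S$ each. In any fan, at most $N/16+r(3\delta+\sqrt\delta)N$ paths neither fail nor have an upper vertex whose subtree contains one of these nodes.

The upper vertices of such paths are connected in $H$, so their subtrees have a connected union $Y$ inside one region. Consider the members whose points lie at or beyond a dividing node $e$ next to this region. Let $g$ be the node of $Y$ nearest to $e$. By case 1, fewer than $3\delta N$ of their subtrees contain $g$. Call the other members *short*.

Suppose a short member $w$ has one of our paths, ending at $a$. Since $T_w$ and $T_a$ are disjoint, this contact arises from a pocket. By case 2, $w$ lies in a component of $H-N_H[v]$ with $a$ in its neighborhood. Hence $T_a$ contains the node of $T_v$ nearest to $T_w$.

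That node lies in $Y$, so it is also the node of $T_v$ nearest to every short member. Therefore $a$ separates all short members from $v$. By case 3 they number fewer than $\sqrt\delta N$. This proves the claim, and for small $\delta$ we obtain (6).

**If the group is an $o(1)$-clique,** let all paths fail when $\mathcal S$ has $N^2/512$ non-edges in $H$. This adds $o(1)$ to $F$. A chordal graph on $N$ vertices with clique number $N-t$ has at least $t^2/2$ non-edges, as a perfect elimination order shows. So if the paths do not all fail, one node lies in all but $N/16$ of the subtrees.

Extend these subtrees to a new leaf, and use it as their point and as the only dividing node. No upper vertex contains it. Thus, if $b>0$, the inequality $F\ge\frac34$ is valid and violated, and we restart. We may therefore assume $b=0$.

**If the group is a cohort,** say of level $j$ and size $C$, treat together all its steps with $N$ between the same two consecutive powers of two. Choose $O(C/N)$ nodes so that each remaining region has at most $N/64$ points of the cohort and at most two neighboring nodes. The second condition is obtained by adding least common ancestors.

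For each step, $O(1)$ of these nodes satisfy the claim. To see this, contract the regions, take weighted centroids repeatedly, and replace a chosen region by its neighbors.

A vertex is upper in $\tilde O(1)$ steps. Sum (6) over the steps, and apply (7) to the call of the cohort with the weights $\omega^*$ and $\Lambda=\tilde O(s_j)$. This gives the valid inequality

$$\sum b\left(\tfrac34-F\right)\le\tilde O(C/N)\,(\Lambda+\Phi/\Lambda).$$

We test it at each step, using the steps, cohort and weights seen so far. By (R), $\sum b=\tilde O(Cs_j/N)$. Since $f=O^*(N)$, we get $\sum fb=O^*(Cs_j)$. Summing over the cohorts proves Lemma 4.1. ∎

## 5 Reducing the depth

The second half of a call applies one phase to each job given by Lemma 4.1. Write $s'=s/\rho$, and let $\theta$ be the current tolerance.

**Lemma 5.1.** *The phase produces calls of level $i-1$ with tolerance $O(\sqrt\theta)$; for $i=1$ it places all active vertices. It owns $O^*(s)$ vertices, and $O^*(\text{volume}/s)$ in expectation. Moreover,*

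$$P_{i-1}\le\tilde O(\kappa)P_i+O^*(k+B),\qquad s_iC_i=O^*(k+P_i+B).\tag{8}$$

*The vertices placed at this level other than by cuts cost $O^*(k+P_i+B)$ in total.*

*Proof.* First cut every active $u$ with $d(u)+\hat d(u)>\eta s'$. Now active vertices have at most $s'$ fat partners, and the existing upper representatives have no active fat partners.

### Step 1: peeling

This step is recursive, and we call its instances *generations*. A generation has a threshold $t$ and a set $Z\subseteq X$ of *old* vertices; the other boundary vertices are *new*. Some active vertices are *flagged*, and flags are inherited. Initially $t=10\theta$, nothing is flagged, and $Z$ consists of the vertices that are outside the core or have a bad pair.

An upper vertex $y$ is *far* from $u$ if $\phi_u(y)>t$, or if $y$ is a representative adjacent to $u$. A pair $(z,u)$ is *exposed* if it is fat or a contact of a source of $z$ is far from $u$. Here we disregard the source $z$ itself when $z\in N(u)$ and $\phi_u(z)\le t$.

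Initially every exposed pair is bad. Indeed, let $w$ be a source of a good pair with $x_{uw}\le\eta$. A direct contact $y$ has $\phi_u(y)\le\theta+\eta$. A contact through a pocket has $\sigma_u(w,y)\le4\theta$ by (4), (J2) and (J3), so $\phi_u(y)\le6\theta$. Finally, if $z$ is clean for a representative adjacent to $u$, then $x_{zu}\ge\frac12$.

Let $A_0$ be the active set at the start of the generation. Flag $u$ as soon as both of the following hold:

- at least $|A_0|/\kappa$ vertices of $A_0$ are far from $u$;
- at least $|Z|/\kappa$ old vertices are exposed at $u$.

By the first condition, a generation flags $\tilde O(\kappa s)$ vertices.

We maintain a bound $D$, initially $\tilde O(s)$, on the number of unflagged $u$ with $\phi_u(y)>t$, for every upper $y$. In a stage, the unflagged vertices have clocks of rate $1$ for time $\Theta(\log n/D)$. When $q$ rings, seal by $q$ with

$$S_0=\{y:\phi_q(y)\le t+4\eta\},\qquad S_1=\{y:\phi_q(y)\ge t+6\eta\}.$$

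These sets are far enough apart by (1) and (J2). A boundary vertex $z$ adjacent to the sealed set is clean if $z\in N(q)$, $\phi_q(z)\le t$, and none of its other sources lies in the set. Otherwise it is a passenger and leaves the core. Anchors are clean. A passenger was exposed at $q$, unless it has just been cut.

Every upper vertex other than $q$ that survives has $\phi_q\le t+8\eta$. So at the end of the stage we may add $8\eta$ to $t$ and halve $D$. Stop when $D<s'$, and call the remaining job the *residue*. Since $\phi_u(u)\ge1-\eta$, the residue has no unflagged vertex when $s'=1$. By Lemma 3.1 applied to its gate, a pocket takes part in $O(\log n)$ operations per stage.

Each block starts a new generation with threshold $20t$. Its old vertices are its old passengers. Its core is a $3t$-clique by (2), and the core vertices have $\lambda(z)\le4t$. Recenter every unflagged $u$ of the block for which either

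- $\phi_u(v)>20t$ for $v=q$ or some gate vertex $v$, or
- some core vertex with at most $s'$ fat partners in the block is exposed at $u$, for the threshold $20t$, and this pair is not fat.

By Lemma 3.1 there are $O(D)$ such vertices. Apart from fat pairs, the core now has exposed pairs at unflagged vertices only through vertices $z$ with more than $s'$ fat partners in the block. Each of these has $O(D)$, by Lemma 3.1 with $Q=\{z\}$. Over the whole level, all these core pairs number $O^*(k)$.

Since $q$ was unflagged, the block has fewer than $|A_0|/\kappa$ active vertices or fewer than $|Z|/\kappa$ old ones. So a branch has at most $2h^2+2$ generations, and $t=O(\theta)$ throughout.

**Counting passengers.** Count the old and the new vertices separately. Let $E$ be their number of exposed pairs at unflagged vertices at the start of a generation, plus those brought by vertices cut during it. An *event* is a vertex becoming a passenger of a new representative $q$.

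An event creates $O(D)$ exposed or bad pairs at unflagged vertices. These occur at the recentered vertices, those with $\phi_u(q)>t$, the fat partners of $q$, and the gate, whose unflagged part is bounded by $(\ast)$.

Call an event *primary* if it comes from one of the $E$ pairs. By the end of the stage with bound $D$, the elapsed time is $\tilde O(1/D)$. So the expected number of primary events so far is $\tilde O(E/D)$.

Any other event seals up a source created in this generation and replaces it by one new source. Hence the number of such sources present never exceeds the number of primary events. Each is far from $O(D)$ unflagged vertices, so it is sealed up at rate $O(D)$.

The stage therefore has $\tilde O(E/D)$ events in expectation. The generation has $\tilde O(E/s')$ events and creates $\tilde O(E)$ pairs. A vertex that becomes a passenger in the operation that cuts it is covered by adding $\tilde O(s)$ to $E$.

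There are $O(1)$ generations on a branch. So over the level, the total count of exposed and newly bad pairs at unflagged vertices is

$$\tilde O(P_i)+O^*(k+B)\ \text{ for old vertices},\qquad O^*(k+B)\ \text{ for new ones}.\tag{9}$$

### Step 2: splitting the flagged vertices

Let $\Sigma$ be the flagged set of a residue. Go through it in a fixed order, and select each vertex $q$ with probability $1/s'$, in the job in which it is then active. At most $\rho^2$ vertices are selected.

For a selected $q$, first remove its fat partners from the core. Let $S_0$ be the set of contacts of the core vertices outside $N(q)$. Let $S_1$ be the set of upper non-neighbors of $q$ at distance at least $\eta$ from $S_0$ in the skeleton minus $N[q]$. Seal by $q$. The clean vertices are the core vertices adjacent to $q$, and no other core vertex is adjacent to the sealed set. In the block, frame by $q$. The gates of the outer jobs join their cores.

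**The cores remain $O(t)$-cliques.** The new anchor $q$ is adjacent to the whole core. So each framing adds only $\eta$ to the linking errors and, by (2) and (5), to the values $\lambda(z)$. A vertex joining the core starts with $\lambda\le\eta$, and hence always has $\lambda=O(\rho^2\eta)$.

Maintain numbers $e(v)$ with $1-x_{vv'}\le e(v)+e(v')$ on the core. Initially take $e(v)=O(t)$ with $e(v)\ge\lambda(v)$. A sealing gate vertex reached from $v$ can take $e(v)+\lambda(v)+O(\eta)$, by (1) and (2). A framing gate vertex can take $O(\rho^2\eta)$, by (5). Thus all values are $O(t)+O(\rho^4\eta)=O(t)$.

Fix $\tau=O(t)$ sufficiently large. The final jobs of this step have the following property.

$(\ast\ast)$ If $p$ is upper and $p'$ is upper or in the core, then $O(s'\log n)$ flagged vertices $u$ have $\sigma_u(p,p')>\tau$ and are not adjacent to both.

To see this, suppose such a vertex $u$ were selected. In the first job of the sealing, all pairs of this kind other than those involving $u$ have $\sigma_u\le\tau$, because all upper vertices are reached from the core. The same holds in each outer job, by (5). In the inner job both vertices are adjacent to $u$. So selecting $u$ would have destroyed the pair. A surviving pair has therefore passed $O(s'\log n)$ such trials, with high probability.

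For each selected $q$, *taint* the unflagged vertices that lie in its gate, are its fat partners, or have $\phi_u(y)>t+\tau+3\eta$ for $y=q$ or some $y$ in its gate. By $(\ast)$ and Lemma 3.1 these number $O(s')$. At an untainted unflagged vertex, the new sources and new core vertices have $\phi_u\le t+\tau+4\eta$. For framing gates this follows from (1), applied through $q$.

### Step 3: new centers

In each final job of Step 2, remove from the core the vertices with more than $s'$ active fat partners. Suppose first that the job has more than $s'$ flagged vertices.

If all pairs in $A\cup K$ have $x>\tau$, then by $(\ast)$ only $O(s')$ active vertices are unflagged. Taint them and place all of $A$.

Otherwise take $a,b\in A\cup K$ with $x_{ab}\le\tau$. Let $Q$ be the set of their flagged active common neighbors, which is a $\tau$-clique by (1) and (2).

If $u\in Q$ and $v\in K$ have $x_{uv}\le\eta$, then $\sigma_u(a,v)+\sigma_u(v,b)\ge1-\tau-\eta$. By $(\ast\ast)$, each core vertex therefore misses $\tilde O(s')$ vertices of $Q$.

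Call $u\in Q$ *unsuitable* if $x_{uv}<1-3\sqrt\tau$ for some $v\in K$. If there are more than $\tilde O(s'/\sqrt\tau)$ of these, a greedy choice gives $r=\lceil1/\sqrt\tau\rceil$ such pairs $(u_j,v_j)$ with $u_jv_l\in E(G)$ for all $j\ne l$. Test

$$\sum_j(1-x_{u_jv_j})\le1+\sum_{j<l}(2-x_{u_ju_l}-x_{v_jv_l}).$$

This is valid, because two missing pairs together with the edges $u_ju_l$ and $v_jv_l$ form a hole. It is violated by at least $\frac12$. So we may assume that $\tilde O(s')$ vertices are unsuitable.

Place the suitable vertices and add them to the core, which is now a $3\sqrt\tau$-clique. Taint the $O(s')$ unflagged vertices with $\phi_u>t+\tau+3\eta$ at one of them. All but $\tilde O(s')$ of the remaining flagged vertices can take $a$ or $b$ as their center; give them these centers.

In every final job, including those with few flagged vertices, set the tolerance to $\theta'=10\sqrt\tau$. Recenter

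- the flagged vertices that have no new center;
- the flagged vertices that are above a core vertex;
- the unflagged vertices that are above a vertex which joined the core in Step 2 or 3.

The vertices of the third kind are tainted. By Lemma 3.1, using $(\ast\ast)$ for the flagged vertices and $D<s'$ for the others, only $\tilde O(s')$ vertices are recentered. Now every upper vertex has $\tilde O(s')$ vertices above it. All of (J1)–(J4) hold for level $i-1$, except for the bound on the volume.

### Step 4: the volume

By (R), the total volume is $\tilde O(s^2)$. While a job has volume more than $s'^2$, spread its upper vertices, taken as singletons with probabilities proportional to their volumes. Use base length zero on upper vertices.

In any $H$, there are $O(1)$ tree nodes that leave regions with at most a quarter of the volume each. So (6) holds, and $b=\tilde O(s)$. The number of spreading steps is $\tilde O(\text{volume}/s'^2)=O^*(1)$.

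### The totals

In Steps 1 and 2, each representative $q$ assigns weighted length $O(\hat d(q))$. By the sampling rates and (R), these lengths sum to $O^*(\text{volume}/s)$ in expectation and to $O^*(s)$ with high probability. The initial cuts and Step 4 obey the same bounds. Lemma 3.2 now gives the bounds on owned vertices.

Let $\Sigma^+$ be the set of flagged and tainted vertices of a residue. Its size is $O^*(s)$, and $\tilde O(|\Sigma|)$ in expectation, since at most $|\Sigma|/s'$ jobs taint vertices in Step 3. Apart from fat pairs and pairs of cut vertices, every bad pair not yet counted joins a non-core vertex to $\Sigma^+$. We count all such pairs.

When a vertex was flagged, a $1/\kappa$ fraction of the old vertices were exposed at it. The old set only shrinks along a branch. So the old vertices contribute at most $\tilde O(\kappa)$ times the first bound in (9).

A new non-core vertex of a residue comes from an event, a cut, or a removal from the core in Step 2 or 3. The events and removals number $O^*((k+B)/s')$. Each of these vertices, and each cut vertex, contributes $O^*(s)$ pairs. This proves the first part of (8).

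The cohorts consist of cut vertices, vertices leaving the core, and passenger sources. At most $O^*((k+P_i)/s)$ core vertices leave as spare, since they have no other sources. Step 1 has $O^*((k+P_i+B)/s)$ events. In Step 2, each pair of a non-core vertex and a flagged vertex gives a passenger with probability at most $1/s'$. This proves the second part of (8).

Finally, a representative pays only for its passengers. A vertex placed in Step 3 pays for pairs with non-core vertices, which were just counted, and for non-edges with $x>\tau$, which number at most $k/\tau$. ∎

## 6 The approximation results

*Proof of Theorem 1.1.* The first call has no bad pairs, and $\kappa^{h+5}\le\rho^2$. Iterating (8) gives $P_i=O^*(k+B)$ for all $i$, and then $W=O^*(k+B)$.

The phases of Section 4 have $f>\Gamma s$, so they contribute $O^*(W/\Gamma)$ to $B$. Those of Section 5 contribute $O^*(k)$. Hence

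$$B=O^*(k)+O^*(B/\Gamma).$$

Take $\Gamma=\rho^c$ for a sufficiently large absolute constant $c$. Then $B$ and $W$ are $O^*(k)$. By Lemma 5.1, it remains to bound the cost of the cut vertices.

Let $y$ be owned by a phase of level $i$. It was active when this phase began. The vertices for which it pays are of three kinds.

First, there are those in the boundary when the phase began. For the phases of Section 4, they cost $O^*(W)$ in total. For a phase of Section 5, they number $\tilde O(\Gamma s+e)$ per owned vertex. The first term contributes $O^*(\Gamma k)$. For the second, the Section 5 phases of one call together own $O^*(s)$ vertices in expectation, because the call has volume at most $s^2$. Charge this amount to each spare vertex. A spare vertex has load at least $s$ or is owned by a phase of level at least $i$, so the total is $O^*(W+B)$.

Second, there are vertices placed since the phase began that are owned by it or by a nested phase on the current branch. Include here the gates, the representatives, and the cliques of Step 3 on that part of the branch. There are $O^*(1)$ such sets, each of size $O^*(s_i)$. They cost $O^*(B)$ in total.

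Third, there are vertices $z$ cut since the phase began but owned by an enclosing phase, of some level $j\ge i$. Charge the pair to $z$. When $z$ is placed, $\tilde O(1)$ phases nested in its owner are running, and each owns $O^*(s_j)$ vertices altogether. These pairs also cost $O^*(B)$.

The expected cost of a run is therefore $\rho^{O(1)}k=n^{O(1/h)}k$, with an absolute constant in the exponent. Choose $h$ large in terms of $\varepsilon$. At each point of the linear program make $O(\log n)$ runs, and restart if one finds a violated inequality. Otherwise keep the best order. By Markov's inequality it has the required cost with high probability. The recursion has polynomial size, and each operation takes polynomial time. ∎

The second theorem follows by a variant of the kernelization in [12, 16].

*Proof of Theorem 1.2.* Guess $k=\mathrm{opt}$, and compute a fill-in $F_0$ of size at most $8k^2$ by [16]. Let $S$ be the set of its ends. If a vertex outside $S$ lies on a hole, its two neighbors on the hole form a pair of $F_0$; call it a *witness* of that pair.

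A fill-in that omits a pair has an edge at each of its witnesses. So a pair with more than $2k$ witnesses belongs to every minimum fill-in. Add such pairs to the graph, recomputing the witnesses, until none remains. Call the result $G_1$.

Let $Y$ consist of $S$ and the remaining witnesses. Then $|Y|=O(k^3)$, and no vertex outside $Y$ lies on a hole of $G_1$. Apply Theorem 1.1 to $G_1[Y]$ with $\varepsilon/3$, repeating it to amplify the probability. Reduce the result to a minimal fill-in $F$ in polynomial time [18].

Restore the other vertices $v$ one at a time. Since $v$ lies on no hole, each component $C$ of the current induced subgraph of $G_1$ minus $N[v]$ has a clique as its neighborhood. The minimal fill-in $F$ has no edge from $C$ to the outside of $N[C]$, since deleting all such edges would preserve chordality. So $v$ lies on no hole after $F$ is added, and $F$ remains a minimal fill-in. In total we add $O(k^{1+\varepsilon})$ edges. ∎

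## 7 Concluding remarks

Unless NP $\subseteq$ BPP, minimum fill-in is not NP-hard to approximate within any fixed power of $n$ or of the optimum. For comparison, solving it exactly takes time $2^{O(\sqrt k\log k)}+n^{O(1)}$ [8], and the Exponential Time Hypothesis forbids replacing the square root by a smaller power [6].

The main question left is whether a polylogarithmic ratio is possible. Our proof keeps the number of levels constant for two reasons. Every generation loses a power of $\log n$ in the number of bad pairs, and every level takes a square root of the tolerance. It would also be of interest to remove the randomness, and to find an algorithm with this guarantee that is fast enough to order matrices in practice.
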